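# A subspace theorem for periods, and the irrationality exponents of gamma quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Schmidt's subspace theorem from algebraic vectors to logarithms of algebraic points on an arbitrary commutative algebraic group. It follows that every Chowla–Selberg gamma quotient has irrationality exponent exactly 2. So do the beta values $\mathrm B(a,b)$ with $a,b,a+b\in\mathbb Q\setminus\mathbb Z$, all nonzero real algebraic multiples of these numbers, and $E(k)/K(k)$ for rational $k^2\in(0,1)$. We also obtain the optimal linear independence exponent for the periods of a curve over $\mathbb Q$ along a real cycle.

## 1. Introduction

The irrationality exponent $\mu(\xi)$ of a real irrational $\xi$ is the supremum of the $\nu$ for which $|\xi-p/q|<q^{-\nu}$ has infinitely many rational solutions. One always has $\mu(\xi)\ge2$. For a negative fundamental discriminant $D$, with class number $h$ and $w$ roots of unity, put
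$$\operatorname{CS}(D)=\prod_{0<j<|D|}\Gamma(j/|D|)^{\left(\frac Dj\right)w/2h}.$$

### Previous results

Cohen and Zudilin [CZ] used continued fractions to bound $\mu$ for twenty numbers $\alpha\operatorname{CS}(D)$ with $\alpha$ algebraic. For example, they proved $\mu(\operatorname{CS}(-3))<5.548$. Their best bound is $\mu(\operatorname{CS}(-163))<2.478$. Their method does not reach $\operatorname{CS}(-4)$, $\operatorname{CS}(-8)$ or $\operatorname{CS}(-11)$.

In September 2026, OpenAI [OA] proved $\mu(\pi)=2$. That method has since been extended in several directions.

- Liu, Jiang and Zhang [LJZ] proved $\mu(\log r)=2$ for positive rational $r\ne1$.
- G. Chudnovsky treated $\pi/\sqrt d$ and logarithms of algebraic numbers [C1, C2]. He also obtained the optimal exponent for linear forms in logarithms of rationals [C3]; see also [CC2].
- G. and D. Chudnovsky [CC1] proved $\mu=2$ for real periods of CM elliptic curves over $\mathbb Q$. They explicitly leave out quasi-periods and algebraic multiples, and $\operatorname{CS}(D)$ involves both.

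For general commutative groups, Wüstholz's analytic subgroup theorem [Wü] determines when a linear form in logarithms vanishes. Baker's method bounds a nonzero form below by a negative power of its height, with an exponent that is effective but large and dependent on the data [Ga].

### New results

For $N\ge3$ and $e=(e_j)\in\mathbb Q^{N-1}$ put
$$\mathcal G_e=\prod_{j=1}^{N-1}\Gamma(j/N)^{e_j},\qquad f_e(t)=\sum_{j=1}^{N-1}e_j\Big\{\frac{tj}N\Big\}\quad\big(t\in(\mathbb Z/N)^\times\big),$$
where braces denote the fractional part.

**Theorem 1.** *Suppose that $f_e$ takes its values in $\{-1,0,1\}$. Then for every real algebraic $\alpha$, either $\alpha\mathcal G_e$ is rational or $\mu(\alpha\mathcal G_e)=2$.*

For $\operatorname{CS}(D)$, the class number formula gives $f_e(t)=-\left(\frac Dt\right)$. For $\mathrm B(a,b)$ we have $f_e(t)=\{ta\}+\{tb\}-\{t(a+b)\}\in\{0,1\}$. The numbers below are transcendental by theorems of Lindemann and Schneider [Sn], so we obtain the following.

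**Corollary.** *Let $\alpha\neq0$ be real algebraic. For every negative fundamental discriminant $D$, and all rational $a,b$ with $a,b,a+b\notin\mathbb Z$,*
$$\mu(\alpha\operatorname{CS}(D))=\mu\big(\alpha\sqrt{\pi\operatorname{CS}(D)}\big)=\mu(\alpha\,\mathrm B(a,b))=\mu(\alpha\pi)=2 .$$

Theorem 1 also covers every irrational quotient of two such beta values. The next result needs no complex multiplication.

**Theorem 2.** *(a) Let $\omega\ne0$ be a real or purely imaginary period of an elliptic curve $y^2=4x^3-g_2x-g_3$ over $\mathbb Q$, with quasi-period $\eta$. Then $\mu(\eta/\omega)=2$. In particular, $\mu(E(k)/K(k))=2$ for all rational $k^2\in(0,1)$.*

*(b) Let $d\in\{2,3,4,6\}$ and $y(z)={}_2F_1(\frac1{2d},\frac1{2d}+\frac12;1;z)$. Then $\mu(y'(z)/y(z))=2$ for all nonzero rational $z<1$.*

By [CZ, Theorem 4.1], part (b) gives the exact exponent for the whole family of convergent continued fractions with rational parameters and $d\in\{2,3,4,6\}$ studied there.

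In what follows, $G$ is a connected commutative algebraic group over a number field $F$. Its Lie algebra $\mathfrak g$ has a fixed basis. All norms are maximum norms. A *period* is an element of the kernel of the exponential map.

**Theorem 3.** *Let $F=\mathbb Q$, and let $u\in\mathfrak g\otimes\mathbb C$ satisfy $\exp u\in G(\mathbb Q)$. Let $\varpi_1,\dots,\varpi_k$ be periods such that every period is a rational combination of $u,\varpi_1,\dots,\varpi_k$. For each $\varepsilon>0$ there is $c>0$ such that*
$$|\ell(u)|\prod_{j=1}^k\max(1,|\ell(\varpi_j)|)\ge c\,\|\ell\|^{-\varepsilon}$$
*for all linear forms $\ell$ with integer coefficients and $\ell(u)\ne0$.*

Here are two special cases, valid for integers $b_j$ whenever the left side is nonzero.

- Let $\varphi_1,\dots,\varphi_{2g}$ be a basis of the de Rham cohomology of a smooth projective curve of genus $g$ over $\mathbb Q$, and let $\gamma$ be a cycle. The universal vector extension of the Jacobian gives
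$$\Big|\sum_j b_j\int_\gamma\varphi_j\Big|\ge c\,(\max|b_j|)^{-(2g-1)-\varepsilon}.$$
By Dirichlet's theorem, the exponent is optimal when these periods are real and linearly independent over $\mathbb Q$.
- For positive rationals $a_j$, the group $\mathbb G_a\times\mathbb G_m^k$ gives
$$\Big|b_0+\sum_{j\ge1} b_j\log a_j\Big|\ge c\prod_{j\ge1}\max(1,|b_j|)^{-1-\varepsilon}.$$

All these results come from one theorem. Let $\Xi\subset G(F)$ be a finitely generated subgroup. For each embedding $\sigma:F\to\mathbb C$ put
$$\Lambda_\sigma=\exp^{-1}(\sigma\Xi)\subset\mathfrak g\otimes_\sigma\mathbb C .$$
This is a free abelian group whose rank $n$ does not depend on $\sigma$. For nonzero $\ell\in\mathfrak g^*$, let $h(\ell)$ be its absolute logarithmic projective height, and let $\ell^\sigma$ be the induced complex form.

**Theorem 4 (subspace theorem for periods).** *For each $\sigma$ let $\lambda_{\sigma,1},\dots,\lambda_{\sigma,n}$ be a basis of $\mathbb Q\Lambda_\sigma$ over $\mathbb Q$, and let $\varepsilon>0$. There is a finite set of connected algebraic subgroups $H\subset G$, defined over $F$, with the following properties.*

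1. *Each $\operatorname{Lie}H\otimes_\sigma\mathbb C$ contains a nonzero element of $\Lambda_\sigma$.*
2. *Every nonzero $\ell\in\mathfrak g^*$ of sufficiently large height satisfying*
$$\frac1{[F:\mathbb Q]}\sum_\sigma\sum_{j=1}^n\log\frac{|\ell^\sigma(\lambda_{\sigma,j})|}{\|\ell^\sigma\|}\le-(n+\varepsilon)\,h(\ell)\tag{1}$$
*vanishes on one of the $\operatorname{Lie}H$.*

The case $G=\mathbb G_a^d$, $\Xi=\mathcal O_F^d$ gives Schmidt's subspace theorem [Sc], which we do not use. Like that theorem, our results are ineffective. They do not cover $\Gamma(1/3)$ or $\Gamma(1/4)$ themselves; see [NG] for the known bounds on these.

### Method and credit

The framework is that of [OA]: widely separated weights, a curve inequality turned into interpolation by a blow-up, truncation of integrals, and an interpolation determinant in the sense of Laurent [La]. The multiplicity argument goes back to Philippon [Ph] and Faltings [Fa]. The idea of enlarging the set of centres so that every embedding contributes appears in [C2].

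There are four new ingredients.

- The foliation is built from the approximating forms themselves, over an arbitrary semi-abelian base.
- The centres are division points.
- The obstructions to interpolation are confined to finitely many subgroups.
- The determinant is estimated through a nested sequence of clusters. This produces the sum over a full basis in (1).

## 2. Preliminaries

Passing to a subgroup of finite index, we may assume that $\Xi$ is free, with basis $P_1,\dots,P_s$. The period lattice then has rank $n-s$. We assume $n\ge1$, since the case $n=0$ is trivial.

Let $U$ be the maximal vector subgroup of $G$, identified with its Lie algebra. Then $S=G/U$ is semi-abelian. Put $g=\dim S$, and write $\bar p\in S$ for the image of $p\in G$. The torsion of $G$ maps isomorphically onto that of $S$, which is Zariski dense in $S$.

### 2.1. Special subgroups

We call the following subgroups of $G_{\bar F}$ *special*.

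- For a nonzero connected algebraic subgroup $B\subset S_{\bar F}$ with preimage $G_B$: the Zariski closure $\tilde B$ of the torsion of $G_B$.
- The line in $U$ through a nonzero point of $\Xi\cap U$.

Over $\mathbb C$, the group $\tilde B$ is the Zariski closure of the maximal compact subgroup of $G_B(\mathbb C)$. So it is connected, and its Lie algebra contains the periods of $G_B$. Thus the Lie algebra of every special subgroup meets $\Lambda_\sigma$ nontrivially, for any extension of $\sigma$ to $\bar F$.

A connected subgroup of $S$ is determined by its period lattice. Hence there are only countably many special subgroups. Also, $S$ has only finitely many connected subgroups of bounded degree in a given projective embedding, since they form a countable constructible subset of a Chow variety over $\mathbb C$.

### 2.2. A chart

By the primitive element theorem, $S$ has a dense affine open subset over $F$ of the form
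$$S^\circ=\{x=(t_1,\dots,t_g,y,y'):\ f_1(t,y)=0,\ \ y'f_2(t,y)=1\},$$
where $\partial f_1/\partial y$ divides $f_2$. The map $t:S^\circ\to\mathbb A^g$ is étale.

Since $S^\circ$ is affine, there is a section $\iota:S^\circ\to G$. For $\bar p\in S^\circ$ put
$$\upsilon(p)=p-\iota(\bar p)\in U.$$
Let $\eta=\sum_j\eta_j\,dt_j$ be the pull-back by $\iota$ of the $\mathfrak g$-valued Maurer–Cartan form. It is closed, and the $\eta_j$ are vectors of polynomials in $x$.

Near a point $x_0\in S^\circ$, we expand $x=x(\tau)$ in powers of $\tau=t-t(x_0)$. Absolute values on number fields are normalized to extend the usual ones on $\mathbb Q$.

**Lemma 5.** *There are constants $c\ge1$ and $c_v\ge1$, indexed by the places of $\mathbb Q$, with $c_\infty\ge3$ and almost all $c_v=1$, such that the following holds. Let $x_0\in S^\circ(F')$ for a number field $F'\supset F$, let $v$ be a place of $F'$, and put $R=(c_v\max(1,\|x_0\|_v))^c$.*

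*(a) If $v$ is finite, the coefficient of $\tau^\kappa$ in $x(\tau)$ and in each $\eta_j(x(\tau))$ has norm at most $R^{|\kappa|+1}$.*

*(b) If $v$ is archimedean, then $x(\tau)$ is holomorphic and bounded by $R$ on $\|\tau\|\le1/R$. On this polydisc, any holomorphic lift $z(\tau)$ to $\operatorname{Lie}S$ satisfies $\|z(\tau)-z(0)\|\le1$.*

*Proof.* The Jacobian of the two equations with respect to $(y,y')$ is invertible over $F[S^\circ]$. So the increment $Y$ of $(y,y')$ solves an equation $Y=Q(\tau,Y)$. Here $Q$ is a polynomial map with no constant term and no term linear in $Y$ alone, and its coefficients are fixed polynomials in $x_0$.

Choose a scalar $r$ with $|r|_v$ equal to the maximum of $1$ and the absolute values of these coefficients. If $v$ is archimedean, multiply $r$ by a large constant. Substitute $\tau=\tau'/r^2$ and $Y=Y'/r$. The equation for $Y'$ then has $v$-integral coefficients in the finite case, and is a contraction of the unit polydisc in the archimedean case. Iteration gives the bounds for $x(\tau)$.

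The coefficients of $\eta$ and of $dz$ in the basis $dt_j$ are fixed polynomials in $x$. The remaining bounds therefore follow after increasing $c$ and the $c_v$. ∎

Fix a complement $\mathfrak s$ of $U$ in $\mathfrak g$, and identify it with $\operatorname{Lie}S$. Given $\sigma$, define for $z\in\mathfrak s\otimes_\sigma\mathbb C=\mathbb C^g$ the meromorphic function
$$\Phi(z)=z-\upsilon(\exp_Gz).$$
Then $\exp_G\Phi(z)=\iota(\exp_Sz)$. Consequently
$$d\Phi=\exp_S^*\eta,\qquad\lambda=\upsilon(\exp_G\lambda)+\Phi(z)\quad\text{when }\lambda\equiv z \bmod U.\tag{2}$$

**Lemma 6.** *There is an entire function $\vartheta$ on $\mathbb C^g$ such that $\vartheta\Phi$ and $\vartheta\cdot(x\circ\exp_S)$ are entire, with the following property. On each bounded set there is a constant $C$ such that*
$$|\vartheta(z)|^{-1}\le C\max(1,\|x(\exp_Sz)\|)^C\quad\text{whenever }\exp_Sz\in S^\circ .$$

*Proof.* Since $S^\circ$ is affine, $S\setminus S^\circ$ is a divisor, possibly empty. Its pull-back to $\mathbb C^g$ is the divisor of an entire function. Let $\vartheta$ be a high power of that function.

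Suppose that $f$ is an equation of the divisor on an affine open $V\subset S$. Then $1/f$ is regular on $V\cap S^\circ$, so it is a polynomial in $x$ with coefficients regular on $V$. This proves the bound locally, and compactness finishes the proof. ∎

### 2.3. Division points

Let $\Sigma_N$ be the set of $p\in G(\bar F)$ such that $Np=\sum a_jP_j$ with integers $0\le a_j<N$. It has $N^n$ elements. By density of torsion, we can choose a torsion point $p_0$, depending on $N$, such that
$$\Sigma'_N=p_0+\Sigma_N$$
maps into $S^\circ$.

**Lemma 7.** *There is an integer $k_0\ge2$ such that the affine heights of the points $x(\bar p)$, $p\in\Sigma_N'$, are uniformly bounded as $N$ runs over the powers of $k_0$.*

*Proof.* On the standard compactification of $S$ [Se] there is an ample bundle $L_1\otimes L_2$ with $[k]^*L_1=L_1^k$ and $[k]^*L_2=L_2^{k^2}$. Here $L_2$ is pulled back from an ample bundle on the abelian quotient. An associated height $h_S\ge1$ therefore satisfies
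$$h_S(kx)\ge k\,h_S(x)-C_k.$$
In particular, $h_S$ is bounded on torsion points. Since addition is a morphism, we also have $h_S(x+x')\le c\,(h_S(x)+h_S(x'))$ on $S$, for some $c\ge1$.

Take $k_0\ge2c$. If $p\in\Sigma_{k_0N}$, then $k_0p=p'+\sum b_jP_j$ with $p'\in\Sigma_N$ and $0\le b_j<k_0$. Hence
$$h_S(\bar p)\le\tfrac12h_S(\bar p')+C.$$
By induction these heights are bounded. They remain bounded after adding $p_0$ and applying the morphism $x$. ∎

## 3. Interpolation

In this section we work over $\mathbb C$, through a fixed embedding of $\bar F$. Let $\ell_1,\dots,\ell_m\in\mathfrak g^*$, and let $w_0,\dots,w_m$ be positive integers. For $\beta\in\mathbb N^m$ write $w\cdot\beta=\sum_{i\ge1}w_i\beta_i$.

Put $\mathcal X=S^\circ\times\mathbb A^m$, with coordinates $(x,X_1,\dots,X_m)$. The monomial $x^aX^\alpha$ has *weighted degree* $w_0|a|+w\cdot\alpha$.

At a point $(x_0,X^0)\in\mathcal X$ we use the local coordinates
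$$\tau=t-t(x_0),\qquad u_i=X_i-X_i^0+\ell_i\Big(\int_{x_0}^x\eta\Big).\tag{3}$$
The monomial $\tau^\kappa u^\beta$ has *weight* $w_0|\kappa|+w\cdot\beta$. The *weighted order* of a germ is the least weight occurring in its expansion.

**Proposition 8.** *Let $\theta\in(0,1)$ be rational. For every sufficiently large $m$ there are $C_m\ge1$ and a finite set $\mathcal H_m$ of special subgroups with the following property. Assume that:*

1. *$w_i>C_mw_{i-1}$ for $1\le i\le m$;*
2. *no $\ell_i$ vanishes on $\operatorname{Lie}H$ for any $H\in\mathcal H_m$;*
3. *$\mathcal P\subset\mathcal X$ has at most $e^{(1-\theta)m}$ points, and two distinct points of $\mathcal P$ with the same $x$ differ in every $X_i$.*

*Then, for arbitrarily large $T$, the Taylor coefficients of weight $<\theta T$ at all points of $\mathcal P$ can be prescribed arbitrarily by a polynomial of weighted degree $\le T$.*

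### 3.1. Notation

Put $d=g+m$ and
$$(\xi_1,\dots,\xi_d)=(t,X),\qquad(\phi_1,\dots,\phi_d)=(dt_1,\dots,dt_g,\ dX_1+\ell_1\eta,\dots,dX_m+\ell_m\eta).$$
The labels $1,\dots,g$ have weight $w_0$, and the label $g+i$ has weight $w_i$. For a set $I$ of labels, let $w(I)$ be the product of their weights.

Let $\partial_1,\dots,\partial_d$ be the algebraic vector fields dual to the $\phi_j$. They are the coordinate vector fields of (3), so they commute. Each $\partial_j$ lowers weighted order by at most the weight of $j$. Each raises weighted degree by at most $cw_0$, where $c$ depends only on the chart. The weight of a product $\partial^\gamma$ is the sum of the weights of its factors.

Since $\theta e^{1-\theta}<1$, we can choose $\theta<\theta_1<\theta_2<1$ and $\delta>0$ with
$$\theta_2e^{1-\theta}<1-\delta,\qquad\theta_2-3\delta\ge\theta_1(1+3c\delta).\tag{4}$$

For an irreducible curve $\mathcal C\subset\mathcal X$, define
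$$\deg_w\mathcal C=\sum_q\max\Big(0,\max_\xi\frac{-\operatorname{ord}_q\xi}{\text{weight of }\xi}\Big),\qquad\operatorname{mult}_w\mathcal C=\sum_{q\text{ over }\mathcal P}\min_\psi\frac{\operatorname{ord}_q\psi}{\text{weight of }\psi}.$$
Here $q$ runs over the smooth projective model of $\mathcal C$. The function $\xi$ runs over all the coordinates $(x,X)$, and $\psi$ runs over the local coordinates (3).

Suppose that a polynomial has weighted degree $\le A$, has weighted order $\ge A'$ at every point of $\mathcal P$, and does not vanish identically on $\mathcal C$. Counting its zeros and poles gives
$$A'\operatorname{mult}_w\mathcal C\le A\deg_w\mathcal C.\tag{5}$$

### 3.2. The curve inequality

We claim that every irreducible curve satisfies
$$\deg_w\mathcal C\ge\theta_1\operatorname{mult}_w\mathcal C.\tag{6}$$
Suppose that $\mathcal C$ violates (6). The constant $C_m$ and the set $\mathcal H_m$ will be specified in the course of the argument.

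**Step 1: an auxiliary polynomial.** Consider polynomials in $t$ and $X$ of weighted degree $\le\delta T$ in $t$ and $\le(1-\delta)T$ in $X$. As $T\to\infty$, their dimension is asymptotic to
$$\frac{\delta^g(1-\delta)^mT^d}{g!\,m!\,w_0^gw_1\cdots w_m}.$$
The number of linear conditions for weighted order $\ge\theta_2T$ on $\mathcal P$ is asymptotic to
$$\frac{|\mathcal P|\,\theta_2^d\,T^d}{d!\,w_0^gw_1\cdots w_m}.$$
By (4), the second number is smaller once $m$ is large in terms of $\theta$ and the chart. So for large $T$ there is a nonzero such polynomial $Q$ of weighted order $\ge\theta_2T$ on $\mathcal P$.

A derivative of $Q$ of weight $\le3\delta T$ has weighted degree $\le(1+3c\delta)T$ and weighted order $\ge(\theta_2-3\delta)T$. By (4) and (5), it vanishes on $\mathcal C$.

For $0\le j\le d$, let $\mathfrak a_j$ be the ideal generated by the derivatives of $Q$ of weight $\le(2+j/d)\delta T$. Choose irreducible components $Z_j$ of their zero sets with
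$$\mathcal C\subset Z_d\subset\dots\subset Z_0\ne\mathcal X.$$
By dimension, $Z_j=Z_{j+1}$ for some $j$. Put $Z=Z_j$ and $\mathfrak a=\mathfrak a_j$.

Let $(\mathcal O,\mathfrak m)$ be the local ring of $\mathcal X$ along $Z$, and let $r=\operatorname{codim}Z$. The ideal $\mathfrak a\mathcal O$ is $\mathfrak m$-primary. By the Leibniz rule, every $\partial^\gamma$ of weight $\le\delta T/d$ maps it into $\mathfrak m$.

**Step 2: two bounds for a length.** Let $I$ be a set of labels such that $(\phi_j)_{j\in I}$ is a basis of the differentials of $\mathbb C(Z)$. Let $I'$ be a set of labels such that $\xi_{I'}$ is a transcendence basis of $\mathbb C(Z)$. We show that
$$[\mathbb C(Z):\mathbb C(\xi_{I'})]\;w(I)\le C_m\,w(I'),\tag{7}$$
with $C_m$ depending only on $m$, $\theta$ and the chart. Let $J$ and $J'$ be the complements of $I$ and $I'$.

The $\partial_j$ with $j\in J$ form a basis of the normal space to $Z$. Choose generators $(f_j)_{j\in J}$ of $\mathfrak m$ dual to them modulo $\mathfrak m$. List the multi-indices in $\mathbb N^J$ of weight $\le\delta T/d$ as $\gamma_1,\gamma_2,\dots$, in order of nondecreasing length. The sets
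$$\mathfrak b_k=\{f\in\mathcal O:\ \partial^{\gamma_1}f,\dots,\partial^{\gamma_k}f\in\mathfrak m\}$$
are ideals containing $\mathfrak a$. The monomial in the $f_j$ with exponent $\gamma_{k+1}$ lies in $\mathfrak b_k\setminus\mathfrak b_{k+1}$. Hence
$$\operatorname{length}(\mathcal O/\mathfrak a\mathcal O)\ge\frac{(\delta T/d)^r}{r!\,w(J)}.$$

For the upper bound, take $r$ general linear combinations of the generators of $\mathfrak a$. They generate an $\mathfrak m$-primary ideal. Adjoin the two equations of $S^\circ$, which have weighted degree $O(w_0)$. We obtain $r+2$ equations in the unknowns $\xi_{J'},y,y'$ over the field $\mathbb C(\xi_{I'})$, and $Z$ gives an isolated closed point of their zero scheme.

The isolated zeros of such a system, counted with multiplicity over an algebraic closure, number at most the product of the weighted degrees divided by the product of the weights. To see this, translate the zeros off the coordinate hyperplanes, replace each unknown of weight $w$ by a $w$-th power, and apply Bézout's inequality [Fu, §12.3]. Therefore
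$$[\mathbb C(Z):\mathbb C(\xi_{I'})]\operatorname{length}(\mathcal O/\mathfrak a\mathcal O)\le C\,\frac{((1+3c\delta)T)^r}{w(J')},$$
where $C$ depends only on the chart. The two bounds give (7).

**Step 3: one of the forms vanishes on $Z$.** Go through $\phi_1,\dots,\phi_d$ in order, and keep each form that is independent on $Z$ of its predecessors. Let $I_0$ be the set of labels kept. Since $\phi_{g+i}\equiv dX_i$ modulo the $dt_j$, the same procedure applied to the $d\xi_j$ gives the same set. So $I_0$ can serve both as $I$ and as $I'$ in (7).

Let $Y$ be the closure of the projection of $Z$ to $S^\circ$. Suppose that $I_0$ contains all of $g+1,\dots,d$. Then $Z=Y\times\mathbb A^m$. Write $Q=\sum Q_\alpha(t)X^\alpha$ and fix $x_0\in Y$. Choose $\kappa\in\mathbb N^g$ of least length such that some $\partial^\kappa Q_\alpha(x_0)\neq0$. Then $w_0|\kappa|\le\delta T$. By minimality, $\partial^\kappa Q$ restricts on the fibre over $x_0$ to
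$$\sum_\alpha\partial^\kappa Q_\alpha(x_0)X^\alpha\ne0.$$
This contradicts $\partial^\kappa Q\in\mathfrak a$.

So some label $g+i$ is not in $I_0$. On $Z$, the form $\phi_{g+i}$ is a combination of the $\phi_j$ with $j\in I_0$ and $j<g+i$. If it were nonzero, we could exchange one such $j$ for $g+i$. This would give a basis $I$ with $w(I)/w(I_0)\ge w_i/w_{i-1}>C_m$, contrary to (7). Thus
$$dX_i+\ell_i\eta=0\quad\text{on }Z.\tag{8}$$

**Step 4: $Y$ is a point.** Suppose $\dim Y>0$. Let $B\ne0$ be the connected subgroup of $S$ generated by $Y-Y$. We first show that $B$ lies in a finite list.

Let $t_{I_1}$ be any transcendence basis of $\mathbb C(Y)$ chosen among the $t_j$. Adjoin to $I_1$ the labels of $I_0$ exceeding $g$; the corresponding coordinates form a transcendence basis of $\mathbb C(Z)$ over $\mathbb C(Y)$. The resulting set $I'$ has $w(I')=w(I_0)$. So (7) gives
$$[\mathbb C(Y):\mathbb C(t_{I_1})]\le C_m.$$
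This bounds all multidegrees of the closure of $t(Y)$ in $(\mathbb P^1)^g$. Since $t$ is étale, $Y$ is a component of the preimage of that closure. Hence $Y$ has bounded degree in $S$.

The group $B$ is the closure of the image of $Y^{2g}$ under the alternating sum, so it also has bounded degree. By §2.1, it belongs to a finite list depending only on $C_m$ and the chart. We define $\mathcal H_m$ to consist of the groups $\tilde B$ for $B$ in this list.

Now map $Z$ to $G\times\mathbb G_a$ by $(x,X)\mapsto(\iota(x),X_i)$. Let $B'$ be the connected subgroup generated by differences of points of the image. By (8), the invariant 1-form given by $(\ell_i,1)$ pulls back to zero on $Z$. It therefore pulls back to zero under the alternating sum $Z^{2k}\to B'$, which is dominant for large $k$. Hence it vanishes on $B'$.

The group $B'$ maps onto $B$. So $(G_B\times\mathbb G_a)/B'$ is a quotient of $U\times\mathbb G_a$, and has no torsion. It follows that $B'\supset\tilde B\times0$, and that $\ell_i$ vanishes on $\operatorname{Lie}\tilde B$. This contradicts assumption 2.

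**Step 5: conclusion.** Since $Y$ is a point, (8) shows that $x$ and $X_i$ are constant on $\mathcal C$. By assumption 3, $\mathcal C$ contains at most one point of $\mathcal P$. It contains one, say $(x_0,X^0)$, because it violates (6).

Some $X_k$ is nonconstant on $\mathcal C$, and $u_k=X_k-X_k^0$ on $\mathcal C$. Counting zeros and poles of this function gives $\operatorname{mult}_w\mathcal C\le\deg_w\mathcal C$. Since $\theta_1<1$, this is a contradiction, and (6) is proved.

### 3.3. Proof of Proposition 8

Choose a positive integer $W$ such that all $w_i$ divide both $W$ and $\theta W$. Embed $\mathcal X$ in projective space by the monomials of weighted degree $\le W$. Let $\bar{\mathcal X}$ be the closure, and $L$ the hyperplane class.

Let $\mathcal I$ be the ideal sheaf with zero set $\mathcal P$ that is generated at each point by the $\tau_j^{\theta W/w_0}$ and the $u_i^{\theta W/w_i}$. It is algebraic because it has finite colength. Blow up $\mathcal I$, with exceptional divisor $E$.

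On the strict transform of a curve $\mathcal C$ meeting $\mathcal P$, the class $L$ has degree $W\deg_w\mathcal C$, and $E$ has degree $\theta W\operatorname{mult}_w\mathcal C$. So by (6), the class $L-(\theta_1/\theta)E$ has nonnegative degree on these curves. It also has nonnegative degree on curves missing $E$. The same holds on contracted curves, because $-E$ is relatively ample. Hence this class is nef.

The class $L-\epsilon E$ is ample for small $\epsilon>0$, and $\theta_1/\theta>1$. Therefore $L-E$ is ample.

For large $k$, the cohomology of $k(L-E)$ equals that of $\mathcal I^k(kL)$ on $\bar{\mathcal X}$ [Lz, Lemma 5.4.24]. By Serre vanishing, the sections of $kL$ then surject onto $\mathcal O_{\bar{\mathcal X}}/\mathcal I^k$. For large $k$ these sections are polynomials of weighted degree $\le kW$. Every element of $\mathcal I^k$ has weighted order $\ge\theta kW$. Taking $T=kW$ proves the proposition. ∎

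## 4. Proof of Theorem 4

### 4.1. Reduction and choice of parameters

If $\ell\in\mathfrak g^*$ vanishes on the Lie algebra of a special subgroup, it vanishes on that of the sum of its Galois conjugates, which is defined over $F$. So it suffices to prove the theorem with a finite set of special subgroups.

Suppose that no such set exists. By countability, there is a sequence of solutions $\ell$ of (1) with $h(\ell)\to\infty$, such that only finitely many terms vanish on the Lie algebra of any given special subgroup.

Pass to a subsequence on which each ratio
$$-\frac1{h(\ell)}\log\frac{|\ell^\sigma(\lambda_{\sigma,j})|}{\|\ell^\sigma\|}$$
converges. The limits lie in $[0,\infty]$. Replacing the positive limits by suitable smaller finite numbers, we obtain real numbers $\nu_{\sigma,j}\ge0$ such that, along the sequence,
$$|\ell^\sigma(\lambda_{\sigma,j})|\le C\,\|\ell^\sigma\|\,e^{-\nu_{\sigma,j}h(\ell)},\tag{9}$$
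and such that the averages
$$\bar\nu_\sigma=\frac1n\sum_j\nu_{\sigma,j},\qquad\bar\nu=\frac1{[F:\mathbb Q]}\sum_\sigma\bar\nu_\sigma$$
satisfy $\bar\nu>1$.

Order each basis so that $\nu_{\sigma,1}\le\dots\le\nu_{\sigma,n}$. Replace it by a $\mathbb Z$-basis of $\Lambda_\sigma$ that leaves the rational span of $\lambda_{\sigma,j},\dots,\lambda_{\sigma,n}$ unchanged for every $j$. Then (9) still holds. Put $\nu_*=\max\nu_{\sigma,j}$, and fix a rational $\theta<1$ with $\bar\nu\theta>1$.

From now on, **constants $C$ depend only on the data fixed so far**. In particular, they do not depend on the parameters $\varepsilon_1,m,N,w_i,\ell_i,T$ below.

Let $\varepsilon_1\in(0,1/3)$ and the integer $w_0\ge1$ be arbitrary. We shall prove
$$(\bar\nu\theta-1)(1-\theta)\le C\,(\varepsilon_1+1/w_0).\tag{10}$$
This is absurd for small $\varepsilon_1$ and large $w_0$.

We make the remaining choices in the following order.

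1. Take $m$ large enough for Proposition 8 and for (15) below.
2. Let $N$ be the largest power of $k_0$ with $N^n\le e^{(1-\theta)m}$. Let $F'\supset F$ be a number field over which the points of $\Sigma_N'$ are defined.
3. Choose $\ell_1,\dots,\ell_m$ successively, far out in our sequence, and put $w_i=\lceil h(\ell_i)\rceil$. We require that:
   - assumptions 1 and 2 of Proposition 8 hold;
   - $w_1/w_0$ exceeds the affine height of $\upsilon(p)$ for every $p\in\Sigma_N'$;
   - $\ell_i(p-p')\ne0$ for all distinct $p,p'\in\Sigma'_N$ with $\bar p=\bar p'$.

The last requirement can be met because $N(p-p')\in\Xi\cap U$, so it concerns finitely many special lines.

The $N^n$ points
$$\hat p=\big(\bar p,\ \ell_1(\upsilon(p)),\dots,\ell_m(\upsilon(p))\big)\in\mathcal X\qquad(p\in\Sigma_N')$$
then satisfy assumption 3. Finally, let $T\to\infty$ through the values given by Proposition 8. All terms $o(\cdot)$ refer to this last limit.

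### 4.2. The determinant

Form the matrix with rows $(p,\kappa,\beta)$, where $w_0|\kappa|+w\cdot\beta<\theta T$, and columns $(a,\alpha)$, where $w_0|a|+w\cdot\alpha\le T$. Its entry is the coefficient of $\tau^\kappa u^\beta$ in the expansion of $x^aX^\alpha$ at $\hat p$. This expansion is
$$x_p(\tau)^a\prod_{i=1}^m\big(u_i+\ell_i(\upsilon(p)-I_p(\tau))\big)^{\alpha_i},\qquad I_p(\tau)=\int_{\bar p}^{x_p(\tau)}\eta .$$
The number of rows is
$$M\sim\frac{N^n(\theta T)^{g+m}}{(g+m)!\,w_0^gw_1\cdots w_m}.$$
By Proposition 8, some $M\times M$ minor $\Delta\in F'$ is nonzero. Define $b\in[0,\theta]$ by
$$\sum_{\rm rows}w\cdot\beta=bMT.$$

Each entry is homogeneous of degree $\alpha_i-\beta_i$ in $\ell_i$. Hence $\Delta$ is homogeneous in $\ell_i$ of degree $d_i=\sum_{\rm columns}\alpha_i-\sum_{\rm rows}\beta_i\ge0$, and $\sum d_iw_i\le(1-b)MT$.

For a place $v$ of $F'$, let $\Delta_v$ be the $v$-adic absolute value of the same minor after each $\ell_i$ is scaled to have $\|\ell_i\|_v=1$. Put $n_v=[F'_v:\mathbb Q_v]/[F':\mathbb Q]$. The product formula gives
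$$\sum_vn_v\log\Delta_v=-\sum_id_i\,h(\ell_i)\ge-(1-b)MT.\tag{11}$$

Let $R_{p,v}$ be the number $R$ of Lemma 5 for the point $\bar p$. By Lemma 7,
$$\sum_vn_v\log R_{p,v}\le C\quad\text{for every }p.\tag{12}$$

### 4.3. Finite places

In the $i$-th factor of the expansion, delete from $I_p$ the terms of degree $>w_i/w_0$. This amounts to adding to $u_i$ a series of weighted order $>w_i$. That substitution acts unipotently on the jets of weight $<\theta T$, so the minor does not change.

Let $L_i=\operatorname{lcm}(1,\dots,\lfloor w_i/w_0\rfloor)$, so that $\log L_i\le Cw_i/w_0$. The denominators introduced by integration in the truncated $i$-th factor divide $L_i$. By Lemma 5(a), each normalized entry now has absolute value at most
$$R_{p,v}^{\,|a|+|\kappa|}\,\max(1,\|\upsilon(p)\|_v)^{|\alpha|}\prod_i|L_i|_v^{-\alpha_i}.$$

We have $|a|+|\kappa|\le2T/w_0$ and $|\alpha|\le T/w_1$. With these bounds the first two factors depend only on the row. The third depends only on the column, and $\sum_i\alpha_i\log L_i\le CT/w_0$. The ultrametric inequality, (12) and the choice of $w_1$ give
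$$\sum_{v\nmid\infty}n_v\log\Delta_v\le CMT/w_0.\tag{13}$$

### 4.4. Archimedean places

Fix an embedding $\sigma:F'\to\mathbb C$, and normalize $\|\ell_i\|=1$ there. Write $\lambda_j$, $\nu_j$ and $\bar\nu_\sigma$ for the data attached to $\sigma|_F$. Here we use the untruncated integrals. We shall prove
$$\log\Delta_\sigma\le-MT\big[\bar\nu_\sigma\big(\theta(1-\theta)+\theta-b\big)-3\nu_*\varepsilon_1\big]+\mathcal E_\sigma+o(MT),\tag{14}$$
where
$$\mathcal E_\sigma=\frac{CT}{w_0}\sum_{\rm rows}\log R_{p,\sigma}.$$

**Logarithms of the centres.** Logarithms of $P_1,\dots,P_s$, together with a basis of the period lattice, form a basis of $\Lambda_\sigma$. Each point of $\Sigma_N$ has a logarithm whose coordinates in that basis lie in $\frac1N\mathbb Z\cap[0,1)$. The torsion point $p_0$ has a logarithm $\lambda_0$ with $\|\lambda_0\|\le C$. So each $p\in\Sigma_N'$ has a logarithm
$$\lambda(p)=\lambda_0+\frac1N\sum_{j=1}^nc_j(p)\lambda_j,\qquad c_j(p)\in\mathbb Z,\quad|c_j(p)|\le CN.$$

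Let $z_p(\tau)$ be the lift of $x_p(\tau)$ to $\mathbb C^g$ with $z_p(0)\equiv\lambda(p) \bmod U$. By Lemma 5(b), there is a constant $r_0$, independent of the parameters, such that $\|z_p(\tau)\|\le r_0$ for $\|\tau\|\le1/R_{p,\sigma}$.

**One entire function for each column.** Put $T_0=\lfloor T/w_0\rfloor$, so that $T_0\ge|a|+|\alpha|$. To the column $(a,\alpha)$ attach the function
$$\Psi(z,V)=\vartheta(z)^{T_0}\,x(\exp_Sz)^a\prod_i\big(V_i+\ell_i(\lambda_0-\Phi(z))\big)^{\alpha_i}=\sum_{k,\gamma}\psi_{k,\gamma}\,(z/r_0)^kV^\gamma .$$
Here $k\in\mathbb N^g$, and $\gamma\in\mathbb N^m$ satisfies $w\cdot\gamma\le T$.

By Lemma 6, $\Psi$ is a product of $T_0$ entire factors, each bounded by $C$ for $\|z\|\le e^2r_0$ and $\|V\|\le1$. Cauchy's inequality gives
$$|\psi_{k,\gamma}|\le e^{CT/w_0-2|k|}.$$

By (2), we have $\upsilon(p)-I_p(\tau)=\lambda(p)-\Phi(z_p(\tau))$. So the expansion of the column at $\hat p$ equals $\vartheta(z)^{-T_0}\Psi(z,V)$ evaluated at
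$$z=z_p(\tau),\qquad V_i=u_i+\sum_{j=1}^n\frac{c_j(p)}N\,\ell_i(\lambda_j).$$

**Factorization through clusters.** We perform these $n$ translations of $V$ one at a time. For $0\le j\le n$, let $\mathcal J_j$ be the set of triples $(\mathbf c,k,\gamma)$, where $k$ and $\gamma$ are as above and $\mathbf c=(c_1(p),\dots,c_j(p))$ for some $p$. There are at most $CN^j$ choices of $\mathbf c$.

The matrix of our minor factors as $A_{n+1}A_n\cdots A_0$, with the following factors.

- $A_0$ has rows indexed by $\mathcal J_0$, and its entries are the $\psi_{k,\gamma}$.

- For $1\le j\le n$, the matrix $A_j$ has rows $(\mathbf c,k,\gamma)\in\mathcal J_j$ and columns $(\mathbf c',k',\gamma')\in\mathcal J_{j-1}$. Its entry is zero unless $\mathbf c$ extends $\mathbf c'$, $k=k'$ and $\gamma\le\gamma'$. In that case the entry is
$$\prod_i\binom{\gamma_i'}{\gamma_i}\Big(\frac{c_j}N\ell_i(\lambda_j)\Big)^{\gamma_i'-\gamma_i}.$$
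By (9), its absolute value is at most $\exp\big(CT/w_0-\nu_j\,w\cdot(\gamma'-\gamma)\big)$.

- $A_{n+1}$ has rows $(p,\kappa,\beta)$ and columns $(\mathbf c,k,\gamma)\in\mathcal J_n$. Its entry is zero unless $\mathbf c$ is the vector of $p$ and $\gamma=\beta$. In that case the entry is the coefficient of $\tau^\kappa$ in $\vartheta(z_p(\tau))^{-T_0}(z_p(\tau)/r_0)^k$. By Lemmas 5 and 6, its absolute value is at most $R_{p,\sigma}^{CT/w_0}$.

The Cauchy–Binet formula expresses the minor as a sum over chains of $M$-element subsets $J_j\subset\mathcal J_j$, $0\le j\le n$. Put $W_j=\sum_{J_j}w\cdot\gamma$. For a nonzero term, the sum $K=\sum_{J_j}|k|$ does not depend on $j$, and
$$W_0\ge W_1\ge\dots\ge W_n=bMT.$$
Such a term has absolute value at most $(M!)^{n+2}\exp(\mathcal E_\sigma-2K-\Theta)$, where, with $\nu_0=0$,
$$\Theta=\sum_{j=1}^n\nu_j(W_{j-1}-W_j)=\sum_{j=0}^{n-1}(\nu_{j+1}-\nu_j)(W_j-bMT)\ge0.$$

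The sum of $e^{-K}$ over these chains is at most
$$\prod_{j=0}^n\Big(\sum_{\mathcal J_j}e^{-|k|/(n+1)}\Big)^M=e^{o(MT)},$$
because each inner sum grows polynomially in $T$. This also justifies the infinite expansion. Moreover $(M!)^{n+2}=e^{o(MT)}$. It therefore remains to bound $K+\Theta$ from below.

**Counting.** Put $a_j=\theta\,e^{(1-\theta)(n-j)/n}$, so that $a_j<1$. We claim that, for large $T$,
$$K+\Theta\ge MT\sum_{j=0}^{n-1}(\nu_{j+1}-\nu_j)(a_j-b-3\varepsilon_1).$$
This is clear if $K\ge\nu_*MT$. Otherwise, at most $\varepsilon_1M$ elements of $J_j$ have $|k|>\nu_*T/\varepsilon_1$.

The number of elements of $\mathcal J_j$ with $|k|\le\nu_*T/\varepsilon_1$ and $w\cdot\gamma\le(1-\varepsilon_1)a_jT$ is, for large $T$, at most
$$CN^j\Big(\frac T{\varepsilon_1}\Big)^g\,\frac{((1-\varepsilon_1)a_jT)^m}{m!\,w_1\cdots w_m}.$$
Divide by $M$ and use $N\ge e^{(1-\theta)m/n}/k_0$. For large $T$, the quotient is at most
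$$C\Big(\frac{w_0(g+m)}{\varepsilon_1}\Big)^g(1-\varepsilon_1)^m\le\varepsilon_1.\tag{15}$$
The inequality (15) is the condition imposed on $m$ in §4.1. It involves only $\varepsilon_1$, $w_0$ and the fixed data.

Thus at least $(1-2\varepsilon_1)M$ elements of $J_j$ have $w\cdot\gamma>(1-\varepsilon_1)a_jT$. Hence $W_j\ge(a_j-3\varepsilon_1)MT$, which proves the claim.

Finally, we have $b\le\theta$ and $a_j\ge\theta+\theta(1-\theta)(n-j)/n$, while
$$\sum_{j=0}^{n-1}(\nu_{j+1}-\nu_j)\frac{n-j}n=\bar\nu_\sigma,\qquad\sum_{j=0}^{n-1}(\nu_{j+1}-\nu_j)=\nu_n\ge\bar\nu_\sigma .$$
Substituting these in the claim gives (14).

### 4.5. Conclusion

Average (14) over the embeddings of $F'$. By (12), the average of $\mathcal E_\sigma$ is at most $CMT/w_0$. Combining this with (11) and (13), we get
$$\bar\nu\big(\theta(1-\theta)+\theta-b\big)\le1-b+C(\varepsilon_1+1/w_0)+o(1).$$
Since $\bar\nu(\theta-b)\ge\theta-b$, letting $T\to\infty$ gives (10). This contradiction proves Theorem 4. ∎

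## 5. Applications

For an abelian variety $A$, let $A^\natural$ be its universal vector extension. Its invariant 1-forms are identified with $H^1_{\rm dR}(A)$, and its period lattice with $H_1(A,\mathbb Z)$. The pairing between them is integration.

### 5.1. Proof of Theorem 3

We use induction on $\dim G$. We may assume that $u\ne0$ and that $\ell$ is primitive, so that $h(\ell)=\log\|\ell\|$.

Let $\Xi$ be generated by $\exp u$. Among $u,\varpi_1,\dots,\varpi_k$, choose a basis of $\mathbb Q\Lambda$ containing $u$. If the asserted inequality fails with $c=1$, then (1) holds. So, with finitely many exceptions, $\ell$ comes from one of finitely many quotients $G/H$ of smaller dimension, defined over $\mathbb Q$.

Since $H$ is connected, the periods of $G$ surject onto those of $G/H$. The induction hypothesis therefore applies to the images of $u,\varpi_1,\dots,\varpi_k$. The finitely many exceptions are absorbed in $c$. ∎

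### 5.2. A criterion for exponent two

**Lemma 9.** *Let $\xi$ be a real irrational number, and let $\ell',\ell''\in\mathfrak g^*$ be linearly independent. Suppose that $n\geq 1$ and that, for every $\sigma$:*

- *no nonzero element of $\Lambda_\sigma$ is killed by both $\ell'^\sigma$ and $\ell''^\sigma$;*
- *the kernel of $\ell'^\sigma-\xi\ell''^\sigma$ on $\Lambda_\sigma$ has rank at least $n/2$.*

*Then $\mu(\xi)=2$.*

*Proof.* For each $\sigma$, choose a basis of $\mathbb Q\Lambda_\sigma$ with at least $n/2$ members in that kernel.

Let $\nu>2$, let $p/q$ be reduced with $|\xi-p/q|<q^{-\nu}$, and put $\ell=\ell'-(p/q)\ell''$. Then $h(\ell)=\log q+O(1)$ and $\|\ell^\sigma\|\asymp1$. The left side of (1) is at most $-\frac12n\nu\log q+O(1)$. So (1) holds for large $q$, with a fixed $\varepsilon>0$.

By Theorem 4, for large $q$ the form $\ell$ vanishes on one of finitely many $\operatorname{Lie}H$. If two different fractions gave the same $H$, then both $\ell'$ and $\ell''$ would vanish on $\operatorname{Lie}H$. They would then kill a nonzero element of $\Lambda_\sigma$, which is excluded. Hence there are only finitely many such fractions. ∎

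### 5.3. Proof of Theorem 1

Put $\zeta=e^{2\pi i/N}$ and $K=\mathbb Q(\zeta)$. Call $f:(\mathbb Z/N)^\times\to\{0,1\}$ a *type* if $f(t)+f(-t)=1$ for all $t$. We use three known facts.

1. For every type $f$ there is an abelian variety $A$ over $\bar{\mathbb Q}$ *of type $f$*. This means that $A$ has an automorphism $[\zeta]$, and $H^1_{\rm dR}(A)$ has a basis $(\varphi_t)_{t\in(\mathbb Z/N)^\times}$ with $[\zeta]^*\varphi_t=\zeta^t\varphi_t$, such that $\varphi_t$ is holomorphic exactly when $f(t)=0$. This is the classical existence theorem of complex multiplication.

2. Every type equals $f_e$ for some rational vector $e$. If $f_e=0$, then $\mathcal G_e$ is algebraic [KO].

3. If $A$ has type $f_e$, then the periods of $\varphi_1$ are algebraic multiples of $\mathcal G_e$. This is the Gross–Deligne formula [Gr, §4], proved for these abelian varieties in [An]. It extends the Chowla–Selberg formula and Euler's beta integral.

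Let $F\subset\mathbb C$ be a Galois number field, and let $\varpi\in\mathbb C^\times$. A *block for $\varpi$* is a triple $(G,\Xi,\ell)$ over $F$ such that, **for every** $\sigma$, the form $\ell^\sigma$ maps $\mathbb Q\Lambda_\sigma$ bijectively onto $F\varpi$.

Suppose we have blocks for $\varpi'$ and $\varpi''$, and let $\xi\in F\varpi'/\varpi''$ be real and irrational. The product of the two blocks has $n=2[F:\mathbb Q]$. The form $\ell'^\sigma-\xi\ell''^\sigma$ maps its group $\Lambda_\sigma$ into $F\varpi'$, which has dimension $n/2$ over $\mathbb Q$. Lemma 9 therefore gives
$$\mu(\xi)=2.\tag{16}$$

We now construct blocks over every sufficiently large Galois number field $F$.

*A block for $1$.* Take $\mathbb G_a$, with $\Xi=\mathcal O_F$ and the coordinate form.

*A block for $\pi$.* Assume $i\in F$. Take $\mathbb G_m^{[F:\mathbb Q]}$, with $\Xi=0$ and a form whose coefficients are a $\mathbb Q$-basis of $F$.

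*A block for $\mathcal G_e$ when $f_e$ is a type.* Let $A$ have type $f_e$. The key point is that every Galois conjugate of $A$ has the same type. Indeed, suppose $\sigma\zeta=\zeta^s$ and $ss'\equiv1 \bmod N$. The automorphism $([\zeta]^\sigma)^{s'}$ of $A^\sigma$ acts on $\varphi_t^\sigma$ by $\zeta^t$. Also, $\varphi_t^\sigma$ is holomorphic exactly when $\varphi_t$ is.

The space $H_1(A^\sigma,\mathbb Q)$ has dimension one over $K$. By fact 3, the class $\varphi_1^\sigma$ maps it bijectively onto $Kc_\sigma\mathcal G_e$ for some nonzero algebraic $c_\sigma$. There are only finitely many conjugates. So we may take $F$ to contain $K$, a field of definition, and all the $c_\sigma$.

Let $(a_l)$ be a $K$-basis of $F$. Take
$$G=(A^\natural)^{[F:K]},\qquad\Xi=0,\qquad\ell=\sum_la_l\operatorname{pr}_l^*\varphi_1.$$
Since $(\sigma a_l)$ is again a $K$-basis of $F$, this is a block for $\mathcal G_e$.

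Now let $f_e$ take its values in $\{-1,0,1\}$. The sum $f_e(t)+f_e(-t)=\sum e_j$ does not depend on $t$. Since $\mu(1/\xi)=\mu(\xi)$, we may replace $e$ by $-e$ and assume that this sum is $0$, $1$ or $2$.

- If it is $2$, then $f_e=1$. By fact 2 and the reflection formula, $\mathcal G_e/\pi$ is algebraic. Use the blocks for $\pi$ and $1$.
- If it is $1$, then $f_e$ is a type. Use the blocks for $\mathcal G_e$ and $1$.
- If it is $0$, then $f_e=f'-f''$ for two types $f'$ and $f''$. Their values are forced where $f_e\neq0$, and can be chosen equal elsewhere. Write $f''=f_{e''}$. Then $f'=f_{e+e''}$ and $\mathcal G_e=\mathcal G_{e+e''}/\mathcal G_{e''}$. Use the blocks for these two numbers.

In each case, taking $F$ large enough to contain $\alpha$ and any algebraic factor that occurs, (16) proves the theorem. ∎

### 5.4. Proof of Theorem 2

By Schneider's theorem [Sn], a nonzero algebraic de Rham class on an elliptic curve over $\bar{\mathbb Q}$ has nonzero integral over every nonzero homology class. So the ratios below are irrational.

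(a) Apply Lemma 9 to the universal vector extension of the curve, with $F=\mathbb Q$ and $\Xi=0$. Take for $\ell'$ and $\ell''$ the classes of $-x\,dx/y$ and $dx/y$. Here $n=2$, and the kernel contains the cycle of $\omega$. For $E(k)/K(k)$, argue in the same way with the curve $y^2=x(1-x)(1-k^2x)$ and the classes of $(1-k^2x)\,dx/y$ and $dx/y$.

(b) Put $\mathsf F(x)={}_2F_1(\frac1d,1-\frac1d;1;x)$. A classical quadratic transformation gives
$$y(z)=(1-z)^{-1/(2d)}\,\mathsf F(x),\qquad x=\tfrac12\big(1-(1-z)^{-1/2}\big).$$
So $y'/y$ differs by a rational number from
$$\xi=x'\,\mathsf F'(x)/\mathsf F(x),\qquad x'=-\tfrac14(1-z)^{-3/2}.$$

For $d=2,3,4,6$ respectively, the hypergeometric equation of $\mathsf F$ is the Picard–Fuchs equation of the invariant differential $\varphi$ on
$$Y^2=X(X-1)(X-x),\qquad Y^2+XY+\tfrac x{27}Y=X^3,$$
$$Y^2+XY=X^3+\tfrac x{64}X,\qquad Y^2+XY=X^3-\tfrac x{432}.$$
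The fibres at $x=0$ and $x=1$ are multiplicative. The periods of $\varphi$ along the two vanishing cycles are nonzero constant multiples of $\mathsf F(x)$ and $\mathsf F(1-x)$.

Take $F=\mathbb Q(\sqrt{1-z})$ and $\Xi=0$, and let $G$ be the universal vector extension of the fibre at $x$. Put $\ell'=x'\nabla_{d/dx}\varphi$ and $\ell''=\varphi$, where $\nabla$ is the Gauss–Manin connection. These classes form a basis, because $x\neq0,1$ and the Wronskian does not vanish there.

At the given embedding, $\ell'-\xi\ell''$ kills the first vanishing cycle. If $F\ne\mathbb Q$, the other embedding $\sigma$ sends $(x,x')$ to $(1-x,-x')$. There $\ell'^\sigma-\xi\ell''^\sigma$ kills the second vanishing cycle. Lemma 9, with $n=2$, gives $\mu(\xi)=2$. ∎
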